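\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Manifolds with curvature in $L^p$]{A characterization of Riemannian manifolds with curvature in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, among all compact length spaces, the closed Riemannian $n$-manifolds whose curvature tensor belongs to $L^p$. The criterion is a weak-type bound on the Gromov--Hausdorff distances between the balls of the space and Euclidean balls, and a limit formula recovers the $L^p$ norm of the curvature. The result holds for all finite $p>1$ with $p\geq n/2$, including the scale-invariant exponent, and it fails for $p<n/2$. It does for the curvature of a space what theorems of Connes, Sullivan and Teleman and of Frank do for the gradient of a function.
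\end{abstract}

\maketitle

\section{Main result and discussion}

Let $n\geq2$ and let $(X,d)$ be a compact length space. We want to decide, from the distance function alone, whether $X$ is an $n$-dimensional Riemannian manifold with curvature in $L^p$ and, if it is, to compute the norm of the curvature.

We write $B(x,r)$ for closed balls in $X$ and put $B_r:=\{u\in\R^n: |u|\leq r\}$. A relation $S\subset X\times\R^n$ is \emph{admissible} for $(x,r)$ if it contains $(x,0)$ and its two projections contain $B(x,r)$ and $B_r$, respectively. Let
$$
\alpha(x,r):=\frac1r\,\inf_{S\ \rm admissible}\dis S\,,\qquad
\dis S:=\sup_{(y,u),(y',u')\in S}\big|d(y,y')-|u-u'|\big| \,.
$$
Up to a universal factor, $r\alpha(x,r)$ is the pointed Gromov--Hausdorff distance between $B(x,r)$ and $B_r$. A set is \emph{$r$-separated} if distinct points in it have distance greater than $r$. Let $P(\kappa,r)$ be the largest cardinality of an $r$-separated subset of $\{\alpha(\cdot,r)>\kappa\}$, and set
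$$
N_p(\kappa):=\sum_{k\geq0}2^{(2p-n)k}P(\kappa,2^{-k})\,,\qquad
d\nu_p(x,r):=\frac{d\cH^n(x)\,dr}{r^{2p+1}} \,.
$$
Here $\cH^n$ is Hausdorff measure and $\nu_p$ is a measure on $X\times\R_+$. For $p=n/2$, the number $N_p(\kappa)$ simply counts the balls that fail to be $\kappa$-flat.

If a Riemannian metric $g$ is continuous and of class $W^{1,2p}$, its curvature tensor is the distribution given in coordinates by
\begin{equation}\label{eq:rm}
\begin{split}
\Rm_{ijkl}&=(\cL g)_{ijkl}+g_{ab}\big(\Gamma^a_{jk}\Gamma^b_{il}-\Gamma^a_{jl}\Gamma^b_{ik}\big)\,,\\
(\cL g)_{ijkl}&:=\tfrac12\big(\partial_j\partial_kg_{il}+\partial_i\partial_lg_{jk}-\partial_j\partial_lg_{ik}-\partial_i\partial_kg_{jl}\big)\,.
\end{split}
\end{equation}
Finally, for an algebraic curvature tensor $R$ on $\R^n$, let
$$
E_R(u,v):=\frac{R(u,v,u,v)}{6|u-v|}\,,\quad
\|R\|_*:=\inf_w\sup_{u\neq v\in B_1}\left|E_R(u,v)-\Big\langle w(u)-w(v),\frac{u-v}{|u-v|}\Big\rangle\right|,
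$$
where $w$ runs over the smooth vector fields on $\R^n$. This is an $O(n)$-invariant norm; see Remark (d).

\begin{theorem}\label{main}
Let $1<p<\infty$ with $p\geq n/2$, and let $X$ be a compact length space. The following are equivalent.
\begin{enumerate}
\item[(i)] $X$ is isometric to a smooth closed $n$-manifold with a continuous Riemannian metric $g\in W^{1,2p}$ such that $\Rm\in L^p$.
\item[(ii)] $\sup_{\kappa>0}\kappa^pN_p(\kappa)<\infty$.
\item[(iii)] $\alpha\in L^p_{\rm weak}(X\times\R_+,\nu_p)$, and $\inf_{x\in X,\,r\leq1}r^{-n}\cH^n(B(x,r))>0$.
\end{enumerate}
If these conditions hold, then $r^{-2}\alpha(x,r)\to\|\Rm(x)\|_*$ as $r\to0$ for almost every $x$, and
\begin{equation}\label{eq:mainlim}
\lim_{\kappa\to0}\kappa^p\,\nu_p(\{\alpha>\kappa\})=\frac1{2p}\int_X\|\Rm\|_*^p\,d\cH^n \,.
\end{equation}
\end{theorem}

The symbols $\lesssim$ and $O(\cdot)$ hide constants depending only on $n$ and $p$, unless we say otherwise.

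\medskip

\emph{Remarks.} (a) The model for Theorem \ref{main} is a theorem of Frank \cite{Fr1}. It says that, for $1<p<\infty$, a function belongs to $\dot W^{1,p}(\R^n)$ exactly when its mean oscillation on balls is in weak $L^p$ for the measure $r^{-p-1}da\,dr$, and that the analogue of the left side of \eqref{eq:mainlim} is a multiple of $\|\nabla f\|_{L^p}^p$. The case $p=n$ goes back to Connes, Sullivan and Teleman \cite{CoSuTe}, with Semmes, in their work on characteristic classes of rough manifolds. There are extensions to functions on metric spaces \cite{HyKo,HYYZ} and related formulas with difference quotients \cite{Ng,BrVSYu}. In all of these the space is given and a function is tested against constants. We test the space itself against $\R^n$.\\
(b) Condition (ii) presupposes no topology, dimension, measure or doubling property. The manifold and its metric tensor are part of the conclusion. Earlier metric characterizations are discussed in Subsection \ref{sec:history}.\\
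(c) Every continuous metric of class $W^{2,p}$ satisfies (i). Conversely, for $p>n/2$, the usual argument with harmonic coordinates \cite{DTKa} shows that a metric as in (i) is of class $W^{2,p}$ in such coordinates. In this range, therefore, Theorem \ref{main} characterizes the $W^{2,p}$ Riemannian manifolds.\\
(d) If $K$ is the largest absolute value of a sectional curvature of $R$, then
$$
K/15\leq\|R\|_*\leq K/6 \,.
$$
For the upper bound take $w=0$. For the lower bound let $a,b$ be orthonormal and consider the square with vertices $\pm a,\pm b$. The sum of $\langle w(u)-w(v),u-v\rangle$ over its sides equals the sum over its diagonals. For $R(u,v,u,v)$ these two sums are $4R(a,b,a,b)$ and $0$. Hence $\frac23|R(a,b,a,b)|\leq(4\sqrt2+4)\|R\|_*$.\\
(e) The weak norm cannot be replaced by a strong one. Under (iii), if $\alpha\in L^p(\nu_p)$, then the limit in \eqref{eq:mainlim} is zero and so $\Rm=0$. This corresponds to the constancy theorem of Janson and Wolff \cite{JaWo}.\\
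(f) The restriction $p\geq n/2$ is sharp. For $n\geq3$ the flat orbifold $\mathbb T^n/\{\pm1\}$ is not a manifold. It has finitely many singular points, so $P(\kappa,r)$ is bounded, and (ii) holds for every $p<n/2$.\\
(g) Two questions are not settled here. One is the endpoint $n=2$, $p=1$. The other is whether a $\liminf$ suffices in (ii), as Frank \cite{Fr2} recently proved for functions.

\medskip

The next two subsections contain two consequences of the theorem and a comparison with earlier work. In Section \ref{sec:upper} we prove (i)$\Rightarrow$(iii)$\Rightarrow$(ii) and the limit formulas. Section \ref{sec:recon} is devoted to (ii)$\Rightarrow$(i).

\subsection{Compactness and characteristic numbers}

We first record some elementary properties of $\alpha$. We have $\alpha\leq2$, the function $r\mapsto r\alpha(x,r)$ is nondecreasing, and by compactness the infimum defining $\alpha$ is attained. Moreover,
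\begin{equation}\label{eq:mono}
r\,\alpha(y,r)\leq R\,\alpha(x,R)\qquad\text{if}\ d(x,y)\leq R/4\ \text{and}\ r\leq R/4 \,.
\end{equation}
Indeed, if $\alpha(x,R)\leq1/2$ we translate an optimal relation in $\R^n$, and otherwise we use $\alpha\leq2$. Finally, the $\tau$-neighborhood of a relation admissible for $(x,r)$ is admissible for $(x',r')$ whenever $d(x,x')+|r-r'|\leq\tau$, and its distortion is larger by at most $4\tau$. Thus $\alpha$ is continuous, also along Gromov--Hausdorff convergent sequences of length spaces.

\begin{corollary}
Let $n$ and $p$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(a)] For $D,\Lambda<\infty$, the compact length spaces of diameter at most $D$ with $\sup_\kappa\kappa^pN_p(\kappa)\leq\Lambda$ form a compact set in the Gromov--Hausdorff topology. In particular, every limit of such spaces satisfies {\rm(i)}.
\item[(b)] If $n\geq3$ and {\rm(ii)} holds with $p=n/2$, then the Euler characteristic of $X$ and, in the oriented case, its Pontryagin numbers are bounded in absolute value by $C_n\lim_{\kappa\to0}\kappa^{n/2}\nu_{n/2}(\{\alpha>\kappa\})$.
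\end{enumerate}
\end{corollary}

\begin{proof}
(a) By the continuity of $\alpha$, the number $N_p(\kappa)$ is lower semicontinuous in $X$, so the set is closed. We have $P(1/100,2^{-k})=0$ for all but at most $100^p\Lambda$ values of $k\geq0$. At each remaining scale $r=2^{-k}$, every ball of radius $r$ is covered by $C_n$ balls of radius $r/4$. Since $X$ is a length space, it is covered by $C_n^{1+2D/r}$ such balls. Gromov's precompactness criterion applies.

(b) Mollify $g$ in charts and patch with a partition of unity. The resulting smooth metrics converge to $g$ uniformly and in $W^{1,n}$. Their curvatures converge in $L^{n/2}$ by \eqref{eq:rm}, because $\cL$ commutes with mollification and its commutator with a cutoff has order one. Now use the Chern--Weil formulas and \eqref{eq:mainlim}.
\end{proof}

For $p=n/2$, part (a) is in contrast with a bound on $\int|\Rm|^{n/2}$, which allows orbifold points to form in the limit. Such a point would contribute a non-flat ball to $N_{n/2}$ at every small scale.

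\subsection{Metric characterizations of Riemannian manifolds}\label{sec:history}

By a theorem of Nikolaev (see \cite{BeNi}), finite-dimensional spaces without boundary that have two-sided curvature bounds in the sense of Alexandrov are Riemannian manifolds. Fefferman, Ivanov, Kurylev, Lassas and Narayanan \cite{FIKLN} showed that these spaces, with a lower bound on the injectivity radius, are characterized by $\alpha(x,r)\leq Kr^2$. This is the case $p=\infty$, and it is the closest predecessor of Theorem \ref{main}. For surfaces, the theory of Alexandrov and Reshetnyak \cite{Re} treats curvature measures. For $n\geq3$ and finite $p$ we know of no earlier metric characterization. The convergence theory for integral curvature bounds \cite{An,Pe} starts from smooth manifolds, and the harmonic coordinates at the critical exponent in \cite{MaRi} start from a metric tensor with curvature in $L^{n/2,1}$.

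Our reconstruction of $g$ follows the scale-by-scale scheme of the intrinsic Reifenberg theorem of Cheeger and Colding \cite{ChCo}. That scheme gives bi-Lipschitz charts when $\sum_k\sup_x\alpha(x,2^{-k})<\infty$; see \cite{GiVi}. For $p=n/2$, condition (ii) does not provide such a bound, and the resulting metrics need not converge. We overcome this by choosing the nets so that the metric is left unchanged near the points where non-flat balls accumulate (Lemma \ref{nets}). The choice resembles the heavy path decomposition of a tree. Other bi-Lipschitz theorems at a critical exponent, for surfaces and for conformal metrics, are in \cite{To,MuSv,BoLa,BoHeSa}.

We shall repeatedly use the following \emph{rigidity lemma} \cite[Lemma 4.18]{GiVi}: if $f:B_\rho\to\R^n$ changes distances by at most $\sigma<\rho$, then $|f-A|\lesssim\sigma$ for some rigid motion $A$ with $A(0)=f(0)$.

\section{The upper bound on $\alpha$ and its asymptotics}\label{sec:upper}

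We denote the Euclidean metric tensor by $\delta$, and we fix $q$ with
$$
\max\{1,\tfrac n2-\tfrac1{20}\}<q<p \,.
$$
The first lemma replaces the Poincar\'e inequality used for functions. It is important that $q<n/2$ is allowed, although then $W^{2,q}\not\subset L^\infty$.

\begin{lemma}\label{dist}
There is $\eta_0>0$ with the following property. Let $g$ be a continuous metric satisfying $\frac12\delta\leq g\leq2\delta$ in a chart containing $B_8$, let $R$ be an algebraic curvature tensor, and let $0<\eta\leq\eta_0$ satisfy
$$
\|g-\delta\|_{W^{1,2q}(B_8)}^2+|R|^2+\|\cL g-R\|_{L^q(B_8)}\leq\eta \,.
$$
Then there is a smooth $\psi:B_7\to\R^n$ with $\psi(0)=0$ and $|D\psi-I|\lesssim\eta^{1/4}$ such that, for $u,v\in B_2$,
$$
d_g(u,v)=|\psi(u)-\psi(v)|-E_R(\psi(u),\psi(v))+O\big(\eta+|R|\eta^{1/4}\big) \,.
$$
\end{lemma}

\begin{proof}
Let $t:=2$ if $n=2$ and $t:=n-\frac15$ if $n\geq3$, and put $\beta:=1-(n-1)/t>0$. Then $2\leq t\leq2q$ and $W^{1,q}(B_8)\subset L^t(B_8)$.

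\emph{Step 1.} Let $h^R_{ij}(u):=-\frac13R_{ikjl}u^ku^l$, so that $\cL h^R=R$, and put $h:=g-\delta-h^R$. Then $\|h\|_{W^{1,t}}\lesssim\eta^{1/2}$ and $\|\cL h\|_{L^q}\leq\eta$. We claim that
\begin{equation}\label{eq:sv}
h=DV+DV^T+k\,,\qquad\|DV\|_{W^{1,t}}\lesssim\eta^{1/2}\,,\qquad\|k\|_{W^{1,t}}\lesssim\eta \,.
\end{equation}
This is a quantitative form of the Saint-Venant compatibility theorem. We use the operator $T$ of Iwaniec and Lutoborski \cite{IwLu} on forms on $B_8$. It is bounded from $L^a$ to $W^{1,a}$ for $1<a<\infty$, and $\omega=dT\omega+Td\omega$ in positive degree.

The one-forms $\omega_{ij}:=\frac12(\partial_jh_{il}-\partial_ih_{jl})\,du^l$ are skew in $i,j$, and $d\omega_{ij}$ has components $(\cL h)_{ijkl}$. Let $\vartheta_i:=(\frac12h_{ij}+T\omega_{ij})\,du^j$. Since $\omega_{ij}\wedge du^j=-\frac12dh_{ij}\wedge du^j$, we have
$$
d\vartheta_i=(dT\omega_{ij}-\omega_{ij})\wedge du^j=-(Td\omega_{ij})\wedge du^j \,.
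$$
Hence $\|d\vartheta_i\|_{L^t}\lesssim\eta$, while $\|\vartheta_i\|_{W^{1,t}}\lesssim\eta^{1/2}$. With $V_i:=T\vartheta_i$ we get $dV_i=\vartheta_i-Td\vartheta_i$. Taking symmetric parts gives \eqref{eq:sv}.

\emph{Step 2.} Let $f_\sigma$ be the mollification of $f\in W^{1,t}(B_8)$ at scale $\sigma\leq1/2$. Sobolev's inequality gives $\sup_{B_7}|f_\sigma|\lesssim\sigma^{-\beta/2}\|f\|_{W^{1,t}}$. Let $\mu$ be a measure on $B_6$ that gives mass $O(\rho)$ to every ball of radius $\rho$. By Poincar\'e's inequality,
$$
|f_\sigma-f_{\sigma/2}|^t(z)\lesssim\sigma^{t-n}\int_{|u-z|<\sigma}|Df|^t\,du \,.
$$
Integrating against $\mu$ and summing over dyadic scales, we find
\begin{equation}\label{eq:trace}
\|f_\sigma\|_{L^t(\mu)}\lesssim\|f\|_{W^{1,t}}\,,\qquad\|f-f_\sigma\|_{L^t(\mu)}\lesssim\sigma^\beta\|f\|_{W^{1,t}} \,,
\end{equation}
the latter for continuous $f$.

Choose $\sigma^\beta=\eta^{1/2}$ and $\psi(u):=u+V_\sigma(u)-V_\sigma(0)$. Then $|D\psi-I|\lesssim\eta^{1/4}$. For $\tilde g:=\psi^*(\delta+h^R)$, the mollification of \eqref{eq:sv} gives
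$$
g-\tilde g=(h-h_\sigma)+k_\sigma-DV_\sigma^TDV_\sigma+O(|R|\eta^{1/4}) \,.
$$
By \eqref{eq:trace} and $t\geq2$,
\begin{equation}\label{eq:ggt}
\int|g-\tilde g|\,d\mu\lesssim\eta+|R|\eta^{1/4} \,.
\end{equation}

\emph{Step 3.} A shortest curve for $g$ or for $\tilde g$ between two points of $B_2$ stays in $B_6$. (For lengths with respect to continuous metrics, see \cite{Bu}.) Between its first and last visit to a ball of radius $\rho$ it has length $O(\rho)$. Thus its arc length measure may be used in \eqref{eq:ggt}, and $|d_g-d_{\tilde g}|\lesssim\eta+|R|\eta^{1/4}$ on $B_2$. Finally, the geodesics of $\delta+h^R$ between points of $B_3$ are $O(|R|)$-close in $C^1$ to segments. Integrating $h^R$ along a segment gives
$$
d_{\delta+h^R}(u,v)=|u-v|-E_R(u,v)+O(|R|^2) \,.
$$
Since $|R|^2\leq\eta$, the lemma follows.
\end{proof}

\begin{lemma}\label{model}
Let $Y_\tau$, $\tau>0$, be metric spaces. Assume that each contains a copy of $B_{3/2}$ which includes the unit ball of $Y_\tau$ about $0$, and that on this copy
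$$
d(u,v)=|u-v|-\tau E_R(u,v)+o(\tau)
$$
uniformly as $\tau\to0$. Then $\alpha(0,1)=\tau\|R\|_*+o(\tau)$ in $Y_\tau$.
\end{lemma}

\begin{proof}
Let $w$ be smooth with $w(0)=0$. For a suitable $C$, the relation $\{(u,u-\tau w(u)):|u|\leq1+C\tau\}$ is admissible. Its distortion is $\tau$ times the supremum in the definition of $\|R\|_*$, up to $o(\tau)$. This proves the upper bound.

Conversely, suppose that there are admissible relations of distortion at most $\lambda\tau$ along a sequence $\tau\to0$. Fix $\frac12<\rho<1$ and select from each relation a map $f_\tau:B_\rho\to\R^n$. By the rigidity lemma we may assume, after a rigid motion, that $f_\tau(u)=u-\tau w_\tau(u)$ with $w_\tau$ uniformly bounded. Expanding $|f_\tau(u)-f_\tau(v)|$, we obtain
\begin{equation}\label{eq:lin}
\left|E_R(u,v)-\Big\langle w_\tau(u)-w_\tau(v),\frac{u-v}{|u-v|}\Big\rangle\right|\leq\lambda+o(1) \,,
\end{equation}
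uniformly away from the diagonal. This remains true if we compose $w_\tau$ with a Borel nearest point projection onto a finite $\tau$-net, which makes it measurable. A weak-$*$ limit $w$ then satisfies \eqref{eq:lin} almost everywhere, with right side $\lambda$. Since $E_R$ is uniformly continuous, the mollification $w_\sigma$ satisfies it for all $u\neq v$ in $B_{\rho-\sigma}$, with right side $\lambda+o(1)$ as $\sigma\to0$. As $E_R$ is homogeneous of degree three, rescaling gives $\rho^3\|R\|_*\leq\lambda$. Let $\rho\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}. First part]
\emph{Step 1.} Assume (i). Then $\cH^n$ is the Riemannian volume, and the lower bound in (iii) is clear. We use the maximal function $\mathcal M$, as in \cite{Ng,Fr1}. In this step constants may depend on $g$, and we work in finitely many charts.

Given $x$ and small $r$, we rescale by $r$ and make a linear change of variables that turns the mean of $g$ over a coordinate ball of radius $Cr$ about $x$ into $\delta$. By Poincar\'e's inequality, the left side of the hypothesis of Lemma \ref{dist}, with $R=0$, is then at most $Cr^2G(x)$, where
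$$
G:=\big(\mathcal M(|Dg|^{2q}+|\cL g|^q)\big)^{1/q} \,.
$$
We have $G\in L^p$, by \eqref{eq:rm} and $q<p$. If $r^2G(x)$ is small, the graph of $\psi$ over $B_2$ is an admissible relation, and so $\alpha(x,r)\leq Cr^2G(x)$. If $r^2G(x)$ or $r$ is not small, we use $\alpha\leq2$. It follows that
$$
G_*:=\sup_{r>0}r^{-2}\alpha(\cdot,r)\in L^p(X) \,.
$$
The substitution $r=\sqrt\kappa\,\rho$ gives
\begin{equation}\label{eq:subst}
\kappa^p\nu_p(\{\alpha>\kappa\})=\int_X\int_0^\infty\mathbf 1\big(\kappa^{-1}\alpha(x,\sqrt\kappa\,\rho)>1\big)\,\frac{d\rho}{\rho^{2p+1}}\,d\cH^n(x) \,.
\end{equation}
The indicator function is at most $\mathbf 1(\rho^2G_*(x)>1)$, whose integral is $(2p)^{-1}\int G_*^p$. This proves (iii).

\emph{Step 2.} Let $x$ be an $L^{2q}$-Lebesgue point of $Dg$ and an $L^q$-Lebesgue point of $\Rm$. These properties survive smooth changes of coordinates. After a quadratic change we may assume that $x=0$, that $g(0)=\delta$, and that the Lebesgue value of $Dg$ is zero. Put $g_r(u):=g(ru)$. Poincar\'e's inequality, summed over dyadic scales, and \eqref{eq:rm} give
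$$
\|g_r-\delta\|_{W^{1,2q}(B_8)}=o(r)\,,\qquad\|\cL g_r-r^2\Rm(x)\|_{L^q(B_8)}=o(r^2) \,.
$$
So Lemma \ref{dist} applies with $R=r^2\Rm(x)$ and $\eta=o(r^2)$, and its error term is $o(r^2)$. Lemma \ref{model}, in the coordinates $\psi$ and with $\tau=r^2$, yields $r^{-2}\alpha(x,r)\to\|\Rm(x)\|_*$. Dominated convergence in \eqref{eq:subst} now proves \eqref{eq:mainlim}.

\emph{Step 3.} Assume (iii), and let $c>0$ be the infimum there. If $r=2^{-k}$ and $\alpha(x,r)>\kappa$, then \eqref{eq:mono} shows that $\alpha>\kappa/8$ on $B(x,r/3)\times[4r,8r)$. This set has $\nu_p$-measure $\gtrsim c\,r^{n-2p}$. The sets obtained from different $k$, or from different points of an $r$-separated set, are disjoint. Therefore $c\,N_p(\kappa)\lesssim\nu_p(\{\alpha>\kappa/8\})$, which gives (ii).
\end{proof}

\section{The reconstruction of the metric}\label{sec:recon}

From now on we assume (ii). Put $s:=3p/2$, $r_k:=2^{-10k}$ and $\alpha_k:=\alpha(\cdot,r_k)$. For $E\subset X$ let
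$$
\Sigma_l(E):=\sup\Big\{\sum_{x\in F}\alpha_l(x)^s:\ F\subset E\ \text{is $r_l$-separated}\Big\} \,.
$$
Since $2p\geq n$ and $s>p$,
$$
\sum_{l\geq0}\Sigma_l(X)\leq s\int_0^2\kappa^{s-1}N_p(\kappa)\,d\kappa<\infty \,.
$$
In particular, $\sup_x\alpha(x,r)\to0$ as $r\to0$. Let $r_*\geq2^{20}$ be large and then $\epsilon>0$ small, both depending only on $n$ and $p$. After multiplying $d$ by a large power of $2^{10}$, we have
\begin{equation}\label{eq:small}
\sum_{l\geq-1}\Sigma_l(X)\leq\epsilon^s\,,\qquad\alpha(x,r)\leq\epsilon\quad\text{for all}\ x\in X,\ r\leq r_* \,,
\end{equation}
and, for some $\Lambda<\infty$ and all $\kappa>0$,
\begin{equation}\label{eq:weak}
\sum_{l\geq0}r_l^{n-2p}P(\kappa,r_l)\leq\Lambda\kappa^{-p} \,.
\end{equation}

The series $\sum_k\alpha_k(x)$ is not controlled by \eqref{eq:small}. The next lemma says that, for well chosen nets, it is controlled once we omit the scales at which $x$ is very close to the net.

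\begin{lemma}\label{nets}
There are maximal $r_k$-separated sets $Z_k\subset X$, $k\geq0$, such that for all $x\in X$ and $l\geq1$,
$$
\sum_{k\geq l:\ \dist(x,Z_k)>5r_{k+1}}\alpha_{k-2}(x)\lesssim\Big(\sum_{m\geq l-2}\Sigma_m(X)\Big)^{1/s} \,.
$$
\end{lemma}

\begin{proof}
Let $\mu_k(x):=\sum_{m\geq k}\Sigma_m(B(x,2r_k))$. This is nonincreasing in $k$, and $\alpha_k(x)^s\leq\mu_k(x)$. Call $x$ \emph{$k$-heavy} if $\mu_{k+1}(x)>\frac12\mu_k(x)$.

Suppose that $5r_{k+1}<d(x,y)\leq r_k$. The balls of radius $2r_{k+1}$ about $x$ and $y$ are more than $r_{k+1}$ apart, and both lie in $B(x,2r_k)\cap B(y,2r_k)$. Hence
$$
\mu_{k+1}(x)+\mu_{k+1}(y)\leq\min\{\mu_k(x),\mu_k(y)\} \,,
$$
so $x$ and $y$ are not both $k$-heavy. Choose a maximal $r_k$-separated set of $k$-heavy points and extend it to a maximal $r_k$-separated subset $Z_k$ of $X$. Then every $k$-heavy point is within $5r_{k+1}$ of $Z_k$.

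If $k_1<k_2<\ldots$ are the indices in the sum, it follows that $\mu_{k_{i+1}}(x)\leq\frac12\mu_{k_i}(x)$. Since $k_i-2\geq k_{i-2}$ for $i\geq3$, we get $\alpha_{k_i-2}(x)^s\leq2^{3-i}\mu_{l-2}(x)$ for all $i\geq1$. Take $s$-th roots and sum.
\end{proof}

\begin{proposition}\label{recon}
There are a smooth closed $n$-manifold $M$ and smooth metrics $g_k$ on it which converge uniformly to a continuous Riemannian metric $g$ such that $(M,d_g)$ is isometric to $X$. Identifying $M$ with $X$, we have, in a fixed finite atlas and for all $k\geq0$,
\begin{equation}\label{eq:bounds}
|Dg_k|\lesssim1+\sum_{l\geq0}\frac{\alpha_l}{r_l}\,,\qquad|\Rm(g_{k+2})|\lesssim\frac{\alpha_k}{r_k^2} \,.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Approximate charts.} We regard the $Z_k$ as disjoint index sets. For $i\in Z_k$ we write $x_i$ for the corresponding point, and we put $\rho_i:=r_k$ and $\sigma_i:=100\rho_i\,\alpha(x_i,100\rho_i)$. From an optimal relation we select a map
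$$
\psi_i:B(x_i,100\rho_i)\to\R^n\,,\qquad\psi_i(x_i)=0 \,.
$$
It changes distances by at most $\sigma_i$, and every point of $B_{99\rho_i}$ is within $\sigma_i$ of its image. In particular, a ball of radius $20r_k$ contains $O(1)$ points of $Z_k$.

Let $j\in Z_k$ and $i\in Z_k\cup Z_{k+1}$ with $d(x_i,x_j)\leq20r_k$. By the rigidity lemma there is a rigid motion $A_{ij}$, with $A_{jj}=\mathrm{id}$, such that
\begin{equation}\label{eq:A}
|\psi_i-A_{ij}\psi_j|\lesssim\sigma_i+\sigma_j\qquad\text{on}\ B(x_i,50\rho_i) \,.
\end{equation}
If $i\in Z_{k+1}$, $j\in Z_k$, $i'\in Z_k\cup Z_{k+1}$, and the three motions below are defined, then
\begin{equation}\label{eq:cocycle}
|A_{ij}-A_{ii'}A_{i'j}|\lesssim\sigma_i+\sigma_{i'}+\sigma_j\qquad\text{on}\ B_{100r_k} \,.
\end{equation}
Indeed, by \eqref{eq:A} this holds on $\psi_j(B(x_i,20r_{k+1}))$. That set is $O(\epsilon r_k)$-dense in a ball of radius $19r_{k+1}$, and the map to be estimated is affine.

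\emph{Step 2. The inductive statement.} We shall construct $M$ and, for each $k\geq0$, a map $\Psi_k:M\to X$, not necessarily continuous, as well as open sets $U_j\subset M$ and smooth local diffeomorphisms $\phi_j:U_j\to\R^n$ for $j\in Z_k$. Put $e_{-1}:=\epsilon$ and, for $u\in M$,
$$
e_k(u):=\max\big\{\sigma_i/r_k:\ i\in Z_k\cup Z_{k+1},\ d(x_i,\Psi_ku)\leq20r_k\big\}\,,\quad f_k:=e_k+e_{k-1} \,.
$$
Thus $e_k\lesssim\epsilon$ and $\sup e_k\to0$. Let $D_j$ denote differentiation in the local coordinates $\phi_j$. We require the following, with a constant $C_0=C_0(n)\geq1$.
\begin{itemize}
\item[(A)] If $d(\Psi_ku,x_j)\leq4r_k$, then $u\in U_j$. On $U_j$ we have $d(\Psi_ku,x_j)\leq6r_k$ and $|\phi_j-\psi_j\circ\Psi_k|\leq C_0e_{k-1}r_k$.
\item[(B)] On $U_j\cap U_{j'}$ we have $|D_j^m(\phi_{j'}-A_{j'j}\phi_j)|\leq C_0e_{k-1}r_k^{1-m}$ for $0\leq m\leq3$.
\end{itemize}

To start, we use \cite[Theorem 1]{FIKLN}. For a length space of diameter greater than $r$ whose $r$-balls are within Gromov--Hausdorff distance $O(\epsilon r)$ of $B_r$, it provides a complete Riemannian $n$-manifold $M$ that is $(1+O(\epsilon),O(\epsilon r))$-quasi-isometric to the space, has sectional curvature $O(\epsilon r^{-2})$, and has injectivity radius at least $r/2$. We apply it with $r=r_*/2$. Here $M$ is closed and connected.

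Running the Ricci flow for unit time changes the metric by a factor $1+O(\epsilon)$ and gives $|\nabla^m\Rm|\lesssim\epsilon$ for $m\leq3$ \cite{Sh}. If $r_*$ is large, the injectivity radius remains at least $200$ \cite{ChGrTa}. The quasi-isometry $\Psi_0:M\to X$ has $O(\epsilon)$-dense image and satisfies
\begin{equation}\label{eq:qi}
|d(\Psi_0u,\Psi_0u')-d_M(u,u')|\lesssim\epsilon\,(1+d_M(u,u')) \,.
\end{equation}
For $j\in Z_0$ choose $u_j\in M$ with $d(\Psi_0u_j,x_j)\lesssim\epsilon$, and let $U_j$ be the open ball of radius $5$ about $u_j$. Let $\phi_j$ be normal coordinates at $u_j$, rotated by means of the rigidity lemma so that $|\phi_j-\psi_j\circ\Psi_0|\lesssim\epsilon$ up to radius $50$. In these coordinates the metric is $O(\epsilon)$-close to $\delta$ in $C^2$. So the transition maps have second and third derivatives $O(\epsilon)$, and by \eqref{eq:A} they are uniformly $O(\epsilon)$-close to $A_{j'j}$. This gives (A) and (B) for $k=0$. These charts form our fixed atlas.

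\emph{Step 3. The inductive step.} Assume (A) and (B) at level $k$. We take $\epsilon$ so small in terms of $C_0$ that all errors $O(C_0\epsilon r_k)$ below are less than $r_{k+1}/100$. Then the $m$-th derivatives of the transition maps are $O(r_k^{1-m})$ for $1\leq m\leq3$. Throughout this step the implicit constants do not depend on $C_0$.

The $U_j$, $j\in Z_k$, cover $M$, and by (A) the map $\Psi_k$ varies by at most $r_k/10$ near any point. Using (A) once more, we see that
\begin{equation}\label{eq:closed}
\{u\in U_j:\ |\phi_j(u)|\leq3r_k\}\quad\text{is closed in}\ M \,.
\end{equation}
Fix smooth functions $0\leq\zeta,\xi\leq1$ on $\R^n$, with $\zeta=1$ on $B_{3/2}$ and supported in $B_2$, and with $\xi=1$ on $B_{1/4}$ and supported in $B_{1/3}$. By \eqref{eq:closed}, $\zeta_j:=\zeta(\phi_j/r_k)$ and $\xi_j:=\xi(\phi_j/r_k)$ extend smoothly by zero. The $\xi_j$ have disjoint supports. Hence the functions $\zeta_j\prod_{l\neq j}(1-\xi_l)$ have sum at least one. Dividing by this sum, we obtain a partition of unity $(\chi_j)_{j\in Z_k}$ with
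\begin{equation}\label{eq:chi}
|D_{j'}^m\chi_j|\lesssim r_k^{-m}\quad(m\leq3)\,,\qquad\chi_j=1\ \text{where}\ |\phi_j|\leq r_k/4 \,.
\end{equation}

For $i\in Z_{k+1}$ choose $j(i)\in Z_k$ with $d(x_i,x_{j(i)})\leq r_k$, and define
\begin{equation}\label{eq:def}
\phi_i:=\sum_{j\in Z_k}\chi_j\,A_{ij}\phi_j\qquad\text{on}\ U_{j(i)} \,.
\end{equation}
Only indices with $d(x_i,x_j)\leq10r_k$ contribute, so this makes sense. With $A'$ denoting the linear part of $A$, we have on $U_{j(i)}\cap U_j$
$$
\phi_i-A_{ij}\phi_j=\sum_{j'}\chi_{j'}\Big((A_{ij'}A_{j'j}-A_{ij})\phi_j+A'_{ij'}(\phi_{j'}-A_{j'j}\phi_j)\Big) \,.
$$
By \eqref{eq:cocycle}, \eqref{eq:chi} and (B),
\begin{equation}\label{eq:parent}
|D_j^m(\phi_i-A_{ij}\phi_j)|\lesssim C_0f_kr_k^{1-m}\qquad(0\leq m\leq3) \,.
\end{equation}
So $\phi_i$ is a local diffeomorphism, and by (A) and \eqref{eq:A},
$$
|\phi_i(u)|=d(\Psi_ku,x_i)+O(C_0\epsilon r_k) \,.
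$$
Let $U_i:=\{u\in U_{j(i)}:|\phi_i(u)|<5r_{k+1}\}$. It contains all $u$ with $d(\Psi_ku,x_i)\leq4.5\,r_{k+1}$, and $d(\Psi_ku,x_i)\leq5.1\,r_{k+1}$ on it.

For $i,i'\in Z_{k+1}$ we have on $U_i\cap U_{i'}$
$$
\phi_i-A_{ii'}\phi_{i'}=\sum_j\chi_j\,(A_{ij}-A_{ii'}A_{i'j})\phi_j \,.
$$
The errors of the previous level do not appear here. By \eqref{eq:cocycle}, \eqref{eq:chi} and the chain rule, the $m$-th derivatives of this function in the coordinates $\phi_{i'}$ are $O(e_kr_{k+1}^{1-m})$. This is (B) at level $k+1$, if $C_0$ was chosen large enough.

Given $u\in M$, pick $i\in Z_{k+1}$ with $d(\Psi_ku,x_i)\leq r_{k+1}$, and choose $\Psi_{k+1}u$ such that $|\psi_i(\Psi_{k+1}u)-\phi_i(u)|\leq\sigma_i$. By \eqref{eq:parent}, (A) and \eqref{eq:A}, we also have $|\psi_i(\Psi_ku)-\phi_i(u)|\lesssim C_0f_kr_k$. Thus
\begin{equation}\label{eq:move}
d(\Psi_{k+1}u,\Psi_ku)\lesssim C_0f_k(u)\,r_k \,.
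\end{equation}
If $u$ lies in another $U_{i'}$, $i'\in Z_{k+1}$, then the bound just proved for $\phi_{i'}-A_{i'i}\phi_i$ and \eqref{eq:A} give $|\phi_{i'}(u)-\psi_{i'}(\Psi_{k+1}u)|\lesssim e_kr_{k+1}$. This proves (A) at level $k+1$. From now on $C_0$ is fixed and absorbed in the implicit constants.

\emph{Step 4. The metrics.} By \eqref{eq:move} the $\Psi_k$ converge uniformly to a map $\Psi$, and $d(\Psi u,\Psi_ku)\lesssim r_k\sup_{l\geq k}f_l(u)$, which is less than $r_{k+1}$. By \eqref{eq:mono},
\begin{equation}\label{eq:ek}
e_k(u)\lesssim\alpha_{k-1}(\Psi u)\quad(k\geq0)\,,\qquad f_k(u)\lesssim\alpha_{k-2}(\Psi u)\quad(k\geq1) \,.
\end{equation}
Define
$$
g_k:=\sum_{j\in Z_k}\chi_j\,\phi_j^*\delta \,.
$$
Since the $A_{j'j}$ are isometries, (B) and \eqref{eq:chi} show that in the coordinates $\phi_j$, $j\in Z_k$,
\begin{equation}\label{eq:gk}
|D_j^m(g_k-\delta)|\lesssim e_{k-1}r_k^{-m}\qquad(0\leq m\leq2) \,.
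\end{equation}
Together with \eqref{eq:parent}, this gives for the metrics and their Levi-Civita connections
\begin{equation}\label{eq:incr}
|g_{k+1}-g_k|_{g_k}\lesssim f_k\,,\quad|\nabla^{g_{k+1}}-\nabla^{g_k}|_{g_k}\lesssim\frac{f_k}{r_k}\,,\quad|\Rm(g_k)|_{g_k}\lesssim\frac{e_{k-1}}{r_k^2} \,.
\end{equation}

Here is the point of the choice of the nets. Suppose that $d(\Psi u,x_j)\leq5r_{k+1}$ for some $j\in Z_k$. Then $|\phi_j(u)|<r_k/4$, so $\chi_j=1$ near $u$. By \eqref{eq:def}, every chart $\phi_i$ of level $k+1$ at $u$ equals $A_{ij}\phi_j$ near $u$. Hence
$$
g_{k+1}(u)=(\phi_j^*\delta)(u)=g_k(u) \,.
$$
At all other levels we use \eqref{eq:incr} and \eqref{eq:ek}. By Lemma \ref{nets} and \eqref{eq:small}, the series $\sum_k|g_{k+1}-g_k|_{g_k}$ converges uniformly and its sum is $O(\epsilon)$. Thus $g_k$ converges uniformly to a continuous metric $g$. In the fixed atlas, $g$ and all $g_k$ are $\delta+O(\epsilon)$. Summing the second bound in \eqref{eq:incr} and using \eqref{eq:gk}, we find in that atlas, for $j\in Z_k$,
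\begin{equation}\label{eq:H}
|Dg_k|+|D^2\phi_j|\lesssim\epsilon+\sum_{0\leq l<k}\frac{f_l}{r_l} \,.
\end{equation}
In view of \eqref{eq:ek}, the bounds \eqref{eq:bounds} follow once $\Psi$ is known to be an isometry.

\emph{Step 5. The isometry.} Let $\epsilon_k$ denote numbers, independent of the point, with $\epsilon_k\lesssim\epsilon$ and $\epsilon_k\to0$. Given $u\in M$ and $k\geq0$, choose $j\in Z_k$ with $d(\Psi_ku,x_j)\leq r_k$. We work in a chart of level zero in which $|u|\leq1.1$. Since $|D\phi_j|\leq1+O(\epsilon)$, \eqref{eq:closed} implies that the coordinate ball $W$ of radius $\frac32r_k$ about $u$ lies in $U_j$. Let $L:=D\phi_j(u)$. The right side of \eqref{eq:H} is at most $\epsilon_k/r_k$. So, for $u'\in W$,
$$
\phi_j(u')=\phi_j(u)+L(u'-u)+O(\epsilon_kr_k)\,,\qquad g(u')=L^TL+O(\epsilon_k) \,.
$$
By (A) and \eqref{eq:move}, also $\psi_j(\Psi u')=\phi_j(u')+O(\epsilon_kr_k)$. Consequently,
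\begin{equation}\label{eq:iso}
|d(\Psi u,\Psi u')-d_g(u,u')|\lesssim\epsilon_kr_k\qquad\text{if}\ d_g(u,u')\leq r_k \,.
\end{equation}
We apply this with $r_{k+1}<d_g(u,u')\leq r_k$. It shows that the ratio $d(\Psi u,\Psi u')/d_g(u,u')$ lies in $[\frac12,2]$ when $0<d_g(u,u')\leq1$, and that it tends to $1$ uniformly as $d_g(u,u')\to0$. If $\Psi u=\Psi u'$, then $d_g(u,u')\leq1$ by \eqref{eq:qi}, and so $u=u'$. Thus $\Psi$ is continuous and injective.

Suppose that some $y\in X$ is not in the compact set $\Psi(M)$, and let $\Psi u$ be a nearest point of that set. For large $k$, a shortest curve from $\Psi u$ to $y$ contains a point $y'$ with $d(y',\Psi u)=\dist(y',\Psi(M))=r_k/2$. There is $u'\in W$ with $L(u'-u)=\psi_j(y')-\phi_j(u)$. Then $d(\Psi u',y')\lesssim\epsilon_kr_k$, a contradiction.

So $\Psi$ is a homeomorphism that preserves the lengths of curves. Since both spaces are length spaces, it is an isometry.
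\end{proof}

\begin{proof}[Proof of Theorem \ref{main}. Second part]
It remains to show that the metric $g$ of Proposition \ref{recon} is in $W^{1,2p}$ and has curvature in $L^p$. Constants may now depend on $X$. The set $\{\alpha_k>\kappa\}$ is covered by $P(\kappa,r_k)$ balls of radius $r_k$, so \eqref{eq:weak} gives
\begin{equation}\label{eq:vol}
\sum_{k\geq0}r_k^{-2p}\vol\{\alpha_k>\kappa\}\leq C\kappa^{-p} \,.
\end{equation}

\emph{Step 1.} We multiply \eqref{eq:vol} by $\kappa^{s-1}$ and integrate over $(0,2)$. This yields $\sum_kr_k^{-2p}\int\alpha_k^s<\infty$. Since $2p/s=4/3$, the function $F:=\sup_{k\geq0}r_k^{-4/3}\alpha_k$ belongs to $L^s$. Moreover,
$$
\sum_{k\geq0}\frac{\alpha_k}{r_k}\leq\sum_{k\geq0}\min\big\{2r_k^{-1},\,r_k^{1/3}F\big\}\leq CF^{3/4}\in L^{2p} \,.
$$
By \eqref{eq:bounds}, the $g_k$ are bounded in $W^{1,2p}$. Hence $g\in W^{1,2p}$.

\emph{Step 2.} For $K\geq1$ we multiply \eqref{eq:vol} by $p\kappa^{p-1}$ and integrate over $(r_K^2,2)$. This yields
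$$
\sum_{k=0}^Kr_k^{-2p}\int\big(\alpha_k^p-r_K^{2p}\big)_+\leq C\ln\frac2{r_K^2}\leq CK \,.
$$
Since $r_K\leq r_k$ in this sum, we obtain $\sum_{k=0}^K\|\alpha_k/r_k^2\|_{L^p}^p\leq CK$. Therefore $\alpha_k/r_k^2$ is bounded in $L^p$ along a subsequence, and by \eqref{eq:bounds} so is $\Rm(g_{k+2})$. By \eqref{eq:rm} and Step 1, the same holds for $\cL g_{k+2}$ in each chart. The operator $\cL$ is linear, so $\cL g_k\to\cL g$ in the sense of distributions. As $p>1$, we conclude that $\cL g\in L^p$. Using \eqref{eq:rm} once more, we get $\Rm(g)\in L^p$, and (i) is proved.
\end{proof}

\begin{thebibliography}{FIKLN}

\bibitem[An]{An} M.~T.~Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}. Invent. Math. \textbf{102} (1990), 429--445.

\bibitem[BeNi]{BeNi} V.~N.~Berestovskij, I.~G.~Nikolaev, \emph{Multidimensional generalized Riemannian spaces}. In: Geometry IV, Encyclopaedia Math. Sci. \textbf{70}, Springer, 1993.

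\bibitem[BHS]{BoHeSa} M.~Bonk, J.~Heinonen, E.~Saksman, \emph{Logarithmic potentials, quasiconformal flows, and $Q$-curvature}. Duke Math. J. \textbf{142} (2008), 197--239.

\bibitem[BoLa]{BoLa} M.~Bonk, U.~Lang, \emph{Bi-Lipschitz parameterization of surfaces}. Math. Ann. \textbf{327} (2003), 135--169.

\bibitem[BVY]{BrVSYu} H.~Brezis, J.~Van Schaftingen, P.-L.~Yung, \emph{A surprising formula for Sobolev norms}. Proc. Natl. Acad. Sci. USA \textbf{118} (2021), no.~8.

\bibitem[Bu]{Bu} A.~Y.~Burtscher, \emph{Length structures on manifolds with continuous Riemannian metrics}. New York J. Math. \textbf{21} (2015), 273--296.

\bibitem[ChCo]{ChCo} J.~Cheeger, T.~H.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}. J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem[CGT]{ChGrTa} J.~Cheeger, M.~Gromov, M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}. J. Differential Geom. \textbf{17} (1982), 15--53.

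\bibitem[CST]{CoSuTe} A.~Connes, D.~Sullivan, N.~Teleman, \emph{Quasiconformal mappings, operators on Hilbert space, and local formulae for characteristic classes}. Topology \textbf{33} (1994), 663--681.

\bibitem[DTK]{DTKa} D.~M.~DeTurck, J.~L.~Kazdan, \emph{Some regularity theorems in Riemannian geometry}. Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 249--260.

\bibitem[FIKLN]{FIKLN} C.~Fefferman, S.~Ivanov, Y.~Kurylev, M.~Lassas, H.~Narayanan, \emph{Reconstruction and interpolation of manifolds I: The geometric Whitney problem}. Found. Comput. Math. \textbf{20} (2020), 1035--1133.

\bibitem[Fr1]{Fr1} R.~L.~Frank, \emph{A characterization of $\dot W^{1,p}(\R^d)$}. arXiv:2203.01001.

\bibitem[Fr2]{Fr2} R.~L.~Frank, \emph{Another characterization of $\dot W^{1,p}(\R^d)$}. arXiv:2610.03426.

\bibitem[GiVi]{GiVi} N.~Gigli, I.~Y.~Violo, \emph{Notes on the Cheeger and Colding version of the Reifenberg theorem for metric spaces}. arXiv:2406.13771.

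\bibitem[HyKo]{HyKo} T.~Hyt\"onen, R.~Korte, \emph{Characterisations of Sobolev spaces and constant functions over metric spaces}. arXiv:2508.07801.

\bibitem[HYYZ]{HYYZ} T.~Hyt\"onen, D.~Yang, W.~Yuan, Y.~Zhao, \emph{Weak-type characterizations of Sobolev and bounded variation spaces on metric measure spaces}. arXiv:2608.24106.

\bibitem[IwLu]{IwLu} T.~Iwaniec, A.~Lutoborski, \emph{Integral estimates for null Lagrangians}. Arch. Rational Mech. Anal. \textbf{125} (1993), 25--79.

\bibitem[JaWo]{JaWo} S.~Janson, T.~H.~Wolff, \emph{Schatten classes and commutators of singular integral operators}. Ark. Mat. \textbf{20} (1982), 301--310.

\bibitem[MaRi]{MaRi} D.~Martino, T.~Rivi\`ere, \emph{Construction of harmonic coordinates for weak immersions}. arXiv:2510.10601.

\bibitem[M\"u\v Sv]{MuSv} S.~M\"uller, V.~\v Sver\'ak, \emph{On surfaces of finite total curvature}. J. Differential Geom. \textbf{42} (1995), 229--258.

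\bibitem[Ng]{Ng} H.-M.~Nguyen, \emph{Some new characterizations of Sobolev spaces}. J. Funct. Anal. \textbf{237} (2006), 689--720.

\bibitem[Pe]{Pe} P.~Petersen, \emph{Convergence theorems in Riemannian geometry}. In: Comparison geometry, MSRI Publ. \textbf{30}, 1997, 167--202.

\bibitem[Re]{Re} Yu.~G.~Reshetnyak, \emph{Two-dimensional manifolds of bounded curvature}. In: Geometry IV, Encyclopaedia Math. Sci. \textbf{70}, Springer, 1993.

\bibitem[Sh]{Sh} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}. J. Differential Geom. \textbf{30} (1989), 223--301.

\bibitem[To]{To} T.~Toro, \emph{Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds}. J. Differential Geom. \textbf{39} (1994), 65--101.

\end{thebibliography}

\end{document}
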